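\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\def\Qp{\mathbb{Q}_p}\def\Zp{\mathbb{Z}_p}\def\Fp{\mathbb{F}_p}\def\Fq{\mathbb{F}_q}
\def\Fpbar{\overline{\mathbb{F}}_p}\def\Cp{\mathbb{C}_p}
\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}\def\EE{\mathbb{E}}
\def\OO{\mathbb{O}}\def\DD{\mathbb{D}}\def\LL{\mathbb{L}}\def\bA{\mathbf{A}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}\def\cZ{\mathcal{Z}}
\def\OK{\mathcal{O}_K}\def\fm{\mathfrak{m}}\def\x{^{\times}}\def\rbar{\overline{r}}
\def\GL{\operatorname{GL}}\def\PGL{\operatorname{PGL}}\def\Hom{\operatorname{Hom}}
\def\gr{\operatorname{gr}}\def\Div{\operatorname{Div}}\def\Spa{\operatorname{Spa}}
\def\Spd{\operatorname{Spd}}\def\Ig{\operatorname{Ig}}\def\Igs{\operatorname{Igs}}
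\def\diag{\operatorname{diag}}\def\val{\operatorname{val}}\def\Gal{\operatorname{Gal}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Multivariable $(\varphi,\OK\x)$-modules in Hecke families\\ and over arbitrary $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be any prime and $K$ any extension of $\Qp$ of finite degree $d$. Let $\pi$ be the $p$-power torsion representation of $\GL_2(K)$ given by a tower of compact Shimura curves, or by a definite quaternion algebra, at a non-Eisenstein maximal ideal. We attach to $\pi$ local systems on the space of reduced divisors of degree $d$ of the Fargues--Fontaine curve. We identify them, over the whole Hecke algebra, with the $d$-th external symmetric power of the local Galois representation tensored with a faithful multiplicity module. There is no condition on the local Galois representation. For $K$ unramified and $p$ odd, this proves the isomorphism $D_A(\overline\pi)\cong D_A^{\otimes}(\rbar_v(1))^{\oplus n}$ for mod $p$ eigenspaces $\overline\pi$ and lifts it to $p$-adic families.
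\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

Let $p$ be a prime and $K/\Qp$ an extension of finite degree $d$. For $K=\Qp$, Colmez's functor \cite{Col10} extracts a Galois representation from a representation of $\GL_2(K)$. Many of its applications rely on the fact that it works with $p$-adic coefficients and in families.

For $K$ unramified and coefficients in a finite field $\FF$, Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS2} defined a replacement $D_A$, with values in modules over a completed localization $A$ of $\FF[[\OK]]$. In \cite{BHHMS3} they built a functor $D_A^\otimes$ on Galois representations. They conjectured that, up to multiplicity, $D_A$ takes the Hecke eigenspace of a global representation $\rbar$ to $D_A^\otimes(\rbar_v(1))$. Under strong genericity hypotheses, they proved this for semisimple $\rbar_v$. Wang proved it for maximally non-split $\rbar_v$ \cite[Thm.~1.1]{Wang1}, and then in the remaining non-semisimple cases \cite{Wang2}. All these proofs compute both sides explicitly. We give a geometric proof, which needs no genericity and extends to families and to ramified $K$.

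\medskip

Here is our global setting. Let $F$ be a totally real field with a place $v$ such that $F_v=K$. Let $D$ be a quaternion division algebra over $F$, split at $v$ and at no more than one infinite place. Let $U^v\subseteq(D\otimes\mathbb A_F^{\infty,v})\x$ be any compact open subgroup. Let $\fm$ be a maximal ideal of the Hecke algebra at the good places, occurring in the space below, whose Galois representation $\rbar$ is absolutely irreducible. If $D$ is indefinite, with Shimura curves $X_U$ normalized as in \cite{BHHMS3,Wang1}, we put
\[
\Pi=\varinjlim_{U_v}H^1_{\text{\'et}}(X_{U^vU_v,\overline F},\Qp/\Zp)_\fm .
\]
Let $\TT$ be the completed Hecke algebra acting faithfully on $\Pi$. It is a complete noetherian local ring. There is a deformation $r:G_F\to\GL_2(\TT)$ of $\rbar$ such that $\Pi=r\otimes_\TT\pi$ with $\pi=\Hom_{\TT[G_F]}(r,\Pi)$, see \cite[\S5]{Sch18}. If $D$ is definite, we let $\pi$ be the $\fm$-part of the space of locally constant $\Qp/\Zp$-valued functions on $D\x\backslash(D\otimes\mathbb A_F^\infty)\x/U^v$, and we normalize $r$ by the same Hecke polynomials. In both cases we write $r_v=r|_{G_K}$. With $\varepsilon$ the cyclotomic character, the center $K\x$ acts on $\pi$ by
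\begin{equation}\label{central}
\zeta=(\varepsilon\det r_v)^{-1}.
\end{equation}

Let $\Div^n$ be the space of effective divisors of degree $n$ on the Fargues--Fontaine curve of $K$, over $\Fpbar$. Let $\Div^{n,\circ}$ be the locus of reduced divisors. A representation $\rho$ of $G_K$ over a finite ring gives a local system $\underline\rho$ on $\Div^1$. The permutation action descends $\underline\rho^{\boxtimes d}$ to a local system $\rho^{(d)}$ on $\Div^{d,\circ}$. On the other hand, $\Div^d$ parametrizes the nontrivial characters of the additive group $K$ up to scaling. In \S\ref{local} we assemble the twisted Jacquet homology of a smooth representation $\sigma$ into a sheaf $\cW_\sigma$. When this sheaf is \emph{lisse}, it gives a local system $\DD(\sigma)$ on $\Div^{d,\circ}$.

\begin{theorem}[\S\ref{main}]\label{thmA}
There is a finitely generated faithful $\TT$-module $\cM$ such that, for every open ideal $I\subseteq\TT$, the sheaf $\cW_{\pi[I]}$ is lisse and
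\[
\DD(\pi[I])\cong r_v(1)^{(d)}\otimes_\TT\cM/I\cM .
\]
\end{theorem}

For $K$ unramified and $p$ odd, $D_A$ and $D_A^\otimes$ have versions $D_\bA$ and $D_\bA^\otimes$ modulo any power of $p$ (\S\ref{modules}). Restricting Theorem \ref{thmA} to one affinoid gives the following.

\begin{theorem}[\S\ref{main}]\label{thmB}
Suppose that $K$ is unramified and $p$ is odd. For every open ideal $I$, the module $D_\bA(\pi[I])$ is a finitely generated \'etale $(\varphi,\OK\x)$-module, and
\[
D_\bA(\pi[I])\cong D_\bA^\otimes\big(r_v(1)\bmod I\big)\otimes_\TT\cM .
\]
In particular, the eigenspace $\overline\pi=\FF\otimes_{\TT/\fm}\pi[\fm]$ satisfies $D_A(\overline\pi)\cong D_A^\otimes(\rbar_v(1))^{\oplus n}$ with $n=\dim\cM/\fm\cM\geq1$.
\end{theorem}

The results of \cite{BHHMS3,Wang1,Wang2} for division algebras follow from this and the known rank of $D_A$, see Remark \ref{factor}. Since $\cM$ is faithful, the multiplicity is nonzero at every $p$-adic point of $\TT$, classical or not. For the same reason, multiplicity one modulo $\fm$ implies $\cM\cong\TT$. We do not compute $\cM$ in general, and for $p=2$ we do not compare $\DD$ with the $\fm_{I_1}$-adic completion of \cite{BHHMS2}.

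For indefinite $D$, the proof uses the Igusa stack of \cite{DHKZ,Kim} to show that $\underline r_v\boxtimes\cW_\pi$, suitably twisted, descends from $\Div^1\times\Div^d$ to $\Div^{d+1}$ away from the diagonals. This symmetry transports $r$ from the first variable to the others. The definite case follows by level raising.

Several ideas come from elsewhere. The descent is modelled on Drinfeld's Whittaker sheaves \cite{Dri83}. The link between $A$ and divisors is due to \cite{BHHMS3}, following Fargues. The unipotent action on Igusa varieties was studied by Howe \cite{How20}, and our boundary map is an analogue of the $q$-expansions of \cite{CW}. We use supercuspidal types as in \cite{EP20} and level raising as in \cite{BD05}. The appendix combines infinitesimal characters in families \cite{DPS} with Sorgdrager's idea \cite{Sor} of taking symbols of the Casimir operator at several radii.

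\subsection*{Organization of the article}

In \S\ref{local} we define $\cW_\pi$ and compute one stalk under a finiteness condition. In \S\ref{modules} we compare $\DD$ with $D_A$. In \S\ref{geometry} we construct the symmetry, and in \S\ref{main} we prove both theorems. The appendix verifies the finiteness condition.

\subsection*{Notation}

Let $\varpi,v_K,e,\Fq$ be a uniformizer, the normalized valuation, the ramification index and the residue field of $K$. We take $\varpi=p$ if $e=1$. Uniformizers correspond to geometric Frobenius elements. Let $n(x)$ and $\bar n(x)$ be the upper and lower unipotent matrices. Put $\gamma_a=\diag(a,1)$, $N=n(K)\cong K$ and $N_l=n(p^l\OK)$.

Fix a $\Zp$-basis $a_1,\dots,a_d$ of $\OK$ made of the $\varpi^i[\lambda]$, with $0\le i<e$ and $\lambda$ in a basis of $\Fq$. Put $\Gamma_0=\bigoplus\ZZ a_i$ and $\Gamma=\Gamma_0[1/p]$. On a smooth $p$-power torsion $N$-module $Q$, the groups $N_l$ and $p^l\Gamma_0$ have the same cohomology. Poincar\'e duality therefore gives
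\begin{equation}\label{PD}
\varinjlim_lH^j(N_{-l},Q)=H_{d-j}(\Gamma,Q),
\end{equation}
the limit being along corestrictions. The group $N$ acts trivially on \eqref{PD}.

Throughout, $S=\Spa(R,R^+)$ is affinoid perfectoid over $\Fpbar$, and $C$ is a complete algebraically closed nonarchimedean field over $\Fpbar$. We use \cite[Ch.~II, \S VI.1]{FS} for the curve. Let $\cB_n(S)=H^0(\cO(n))$ on the curve of $K$ over $S$. Let $\cB=\cB_1$, and let $\cB^*=\Spd\widehat{K^{\rm ab}}$ be the complement of $0$. The line bundle $\cO(1)$ on the curve of $\Qp$ has sections $1+R^{\circ\circ}$, and we identify its pullback with $\cO(d)$. The trace then identifies $Z=\cB_d$ with the space of continuous characters $\psi:K\to1+R^{\circ\circ}$, with $(a\psi)(x)=\psi(ax)$. We write $Z^\circ\subseteq Z$ for the $K\x$-torsor over $\Div^{d,\circ}$.

\section{The sheaf \texorpdfstring{$\cW_\pi$}{W}}\label{local}

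In this section $\pi$ is any smooth representation of $\GL_2(K)$ killed by $p^s$, and $M=\pi^\vee$ is its Pontryagin dual. The main result is Proposition \ref{stalk}. Increasing $s$ does not change the objects attached to $\pi$.

Put $\OO(S)=W_s(R^\circ)$ and $\EE(S)=W_s(R)/W_s(R^{\circ\circ})$. We call an $\OO(C)$-module $Q$ \emph{firm} if $W_s(C)\otimes Q=0$ and $W_s(\fm_C)\otimes Q=Q$. An almost isomorphism of firm modules is an isomorphism.

\begin{lemma}\label{E}
\begin{enumerate}
\item $\EE$ is a v-sheaf with Frobenius invariants $\ZZ/p^s$. It is acyclic on affinoid perfectoid spaces and takes their cofiltered limits to colimits.
\item For $S$ over $C$, the ring $\OO(S)$ is flat over $\OO(C)$. If $Q$ is firm, $Q\otimes_{\OO(C)}\OO$ is a v-sheaf.
\item For a spatial diamond $T$ over $C$, the module $H^j(T,\EE)$ is firm, and $H^j(T\times_CS,\EE)=H^j(T,\EE)\otimes_{\OO(C)}\OO(S)$.
\item For $X$ proper and smooth over $\Cp$, we have $H^j(X^\diamond,\EE)=H^j(X,\ZZ/p^s)\otimes\EE(\Cp^\flat)$.
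\end{enumerate}
\end{lemma}

\begin{proof}
By d\'evissage we may take $s=1$. The sheaf $\cO^+$ is almost acyclic on affinoids \cite[\S8]{Sch17}. The sheaf $\cO^{\circ\circ}$ is the union of the $c^{1/p^n}\cO^+$, for $c$ a pseudo-uniformizer, and Frobenius minus $1$ is bijective on it. This gives (i). It also gives (ii), since torsion-free $\cO_C$-modules are flat. Part (iii) is clear for affinoid perfectoid $T$, and follows in general by taking a hypercover. Part (iv) follows from \cite[Thm.~5.1]{Sch13}.
\end{proof}

For $\psi\in Z(S)$, let $\EE_\psi(S)$ be $\EE(S)$ with $n(x)$ acting by $[\psi(x)]$. We define a v-sheaf on $Z$ by
\[
\cW_\pi(\psi)=\varinjlim_l\big(\pi\otimes\EE_\psi(S)\big)^{N_{-l}}=\varinjlim_l\Hom^{\rm cont}_{N_{-l}}\big(M,\EE_\psi(S)\big).
\]
The maps $\gamma_a:\cW_\pi(a\psi)\to\cW_\pi(\psi)$ make it $K\x$-equivariant, and $\Phi=\gamma_p\otimes\mathrm{Frob}$ is a semilinear automorphism. The functor $\cW$ is left exact and commutes with filtered colimits. In this way it extends to all $p$-power torsion representations.

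\begin{definition}
We say that $\cW_\pi$ is \emph{lisse} if, v-locally on $Z^\circ$, the pair $(\cW_\pi,\Phi)$ is isomorphic to $(V\otimes\EE,1\otimes\mathrm{Frob})$ for a finite group $V$. Then $\LL(\pi)=\cW_\pi^{\Phi=1}$ is a local system on $\Div^{d,\circ}$, and $\DD(\pi)$ is its Pontryagin dual.
\end{definition}

We next define filtrations. Let $U^j=1+\mathfrak P^j$, where $\mathfrak P$ is the radical of the upper Iwahori order. The \emph{depth} of $g$ is the largest $j$ with $g\in U^j$. Fix a convex function $\omega:\ZZ\to\mathbb Q_{>0}$ which is strictly convex at odd integers, is integral on positive integers, and satisfies $\omega(j+2e)=p\,\omega(j)$. A multiple of a rational approximation of $p^{j/2e}$ will do. If $e=1$ and $p$ is odd, we take $\omega(1)=1$ and $\omega(2)=2$.

For $m$ large, let $H=N_0T_m\overline N_m$ be the image of $N_0U^{2em}$ in $\PGL_2(K)$. Its three factors have the $\Zp$-bases $n(a_i)$, $\gamma_{\exp(p^ma_i)}$ and $\bar n(p^m\varpi a_i)$. For such a generator $g$ of depth $j$, give $b=g-1$ the weight $\omega(j)$. Every element of $\Lambda=\Zp[[H]]$ is uniquely a series in ordered monomials $b^\mu$. For an integer $\tau$ larger than twice each weight, put
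\[
\nu_\tau\Big(\sum c_\mu b^\mu\Big)=\min_\mu\big(\tau v_p(c_\mu)+\text{weight of }b^\mu\big).
\]

\begin{lemma}
The function $\nu_\tau$ defines a ring filtration $F^\bullet$. Its graded ring is the polynomial ring $\Fp[\bar p,y_i,h_i,z_i]$ on the symbols of $p$ and of the three families of generators.
\end{lemma}

\begin{proof}
Let $F^c$ be the closed span of all words of weight at least $c$ in $p$ and the $b$'s. If $g\in H$ has depth at least $j$, so do its Iwahori factors, hence $g-1\in F^{\omega(j)}+p\Lambda$. Take generators of depths $j,j'$, not both in $N_0$. Their commutator lies in $U^{j+j'}$, and $\omega(j+j')>\omega(j)+\omega(j')$ by convexity since $m$ is large. So words can be reordered modulo words of larger weight. Iterating gives $F^c=\{\nu_\tau\ge c\}$.
\end{proof}

Let $(a_i^*)$ be the trace-dual basis of $(a_i)$. Dualizing the lattices $\varpi^j\OK$ shows that $v_K(a_i^*)=c_0-v_K(a_i)$ for a constant $c_0$. It also shows that the leading coefficients $\bar a_i^*$ of the $a_i^*$ of a given valuation form a basis of $\Fq$. Put
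\[
\Delta=\prod_{j=0}^{e-1}N_{\Fq/\Fp}\Big(\sum_{v_K(a_i)=j}\bar a_i^*y_i\Big)\in\Fp[y].
\]

\begin{definition}
Let $\cC'$ be the category of admissible $\pi$ on which an open subgroup of the center acts trivially, and such that all $\Delta h_i$ and $\Delta z_i$ act nilpotently on $\gr M$ for a good filtration of $M$.
\end{definition}

By Artin--Rees, the nilpotence condition is stable under subquotients and extensions. Increasing $m$ replaces $h_i,z_i$ by powers, over which $\gr\Lambda$ is finite. So the condition does not depend on $m$ or $\tau$, and all the good filtrations on $M$ agree up to bounded shifts. Conjugation by $\gamma_p^{-1}$ maps $N_1T_m\overline N_m$ into $H$ and divides weights by at most $p$. Hence
\begin{equation}\label{psi}
\gamma_p^{-1}F^jM\subseteq F^{j/p-O(1)}M .
\end{equation}

Let $(C_*,\nu)$ be a completed algebraic closure of the fraction field of $\Fp[[N_0]]$ for the weight valuation. Let $\psi_*\in Z(C_*)$ be the tautological character. We have $\psi_*\in Z^\circ$. Otherwise $\psi_*=at_1^2t_3\cdots t_d$ with $a\in K\x$ and $t_i\in\cB(C_*)=\fm_{C_*}$. By Abhyankar's inequality, $\psi_*$ would then be defined over a complete field of residual transcendence degree at most $d-2$. But its values generate a field of residual transcendence degree $d-1$.

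Let $D^*(\pi)$ be the module of $\Zp[[N_0]]$-linear maps $f:M\to W_s(C_*)$ with $\nu(f(F^jM))\ge j-O(1)$. Here $N_0$ acts by $[\psi_*]$, and $\nu(\sum p^i[x_i])=\min\nu(x_i)$. By \eqref{psi} this module is stable under
\begin{equation}\label{Phi}
(\Phi f)(u)=\sum_{x\in\OK/p}[\psi_*(x)]\,\mathrm{Frob}\big(f(\gamma_p^{-1}n(-x)u)\big).
\end{equation}

\begin{proposition}\label{stalk}
On $\cC'$, the functor $V(\pi)=D^*(\pi)^{\Phi=1}$ is exact and takes finite values. The natural map $V(\pi)\otimes\EE(C_*)\to\cW_\pi(\psi_*)$ is an isomorphism.
\end{proposition}

\begin{proof}
\textbf{Step 1.} In $(\ZZ/p^s)[[N_0]]$, invert the weighted homogeneous polynomials that are nonzero modulo $p$, and complete. We get a local ring $\mathbf L$, flat over $\ZZ/p^s$, with maximal ideal $(p)$. The graded module of $\mathbf L\widehat\otimes M$ is the corresponding localization of $\gr M$ (cf.\ \cite[\S3.1.1]{BHHMS2}). So $\mathbf L\widehat\otimes M$ is finitely generated, with a good filtration, and is exact in $M$.

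The $\mathbf L$-module $W_s(C_*)$ is free, hence injective. Thus $D^*(\pi)=\Hom_{\mathbf L}(\mathbf L\widehat\otimes M,W_s(C_*))$ is exact in $\pi$ and has finite length. On such a module $\Phi-1$ is surjective with finite kernel, which proves the first assertion. For the second, the five lemma lets us assume $s=1$.

Put $E=\Hom^{\rm cont}_{N_0}(M,C_*/\fm_{C_*})$. Conjugation by powers of $\gamma_p$ identifies $\cW_\pi(\psi_*)$ with $\varinjlim_\Phi E$. We let $\nu$ take values in $(-\infty,0]\cup\{\infty\}$ on $C_*/\fm_{C_*}$.

\textbf{Step 2.} Let $f\in E$ satisfy $\nu(f(M))\ge-B$. We show that, uniformly in $j$ and $l$,
\begin{equation}\label{analytic}
\nu\big((\Phi^lf)(F^jM)\big)\ge j-p^lB-O(1).
\end{equation}
Enlarge $m$ so that $f$ is invariant under $T_m\overline N_m$. The same then holds for $f_l=f(\gamma_p^{-l}\,\cdot\,)^{p^l}$. The group $H$ acts on $H/T_m\overline N_m=\OK$ by M\"obius isometries $x\mapsto g*x$. Summing over $g*x$ instead of $x$, for $x$ in a set of representatives of $\OK/p^l$, we get
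\[
(\Phi^lf)(gu)=\sum_x\psi_*(g*x)\,f_l(n(-x)u).
\]
Now $\psi_*(g*x)=\ell(gn(x))$, where $\ell:\Fp[[H]]\to\Fp[[N_0]]$ is the projection. The map $\ell$ respects filtrations, since it kills every ordered monomial involving $T_m$ or $\overline N_m$. Taking $F^jM=F^j\Lambda\cdot M$ gives \eqref{analytic}.

\textbf{Step 3.} Since $\pi\in\cC'$, the module $\Delta^n\gr M$ is finite over $\Fp[y]$ for some $n$. So there are $u_1,\dots,u_c\in M$ with $\Fp[y]$-independent symbols, and a homogeneous $a\neq0$ of weight $k>0$, such that
\begin{equation}\label{divide}
aF^jM\subseteq\sum_iF^{j+k-\deg u_i}\Fp[[N_0]]\,u_i+F^{j+k+1}M .
\end{equation}
The $u_i$ form a filtered basis of $\mathbf L\widehat\otimes M$.

Suppose that $f\in E$ satisfies $\nu(f(F^jM))\ge j-B'$ for all $j$. Define $\tilde f\in D^*(\pi)$ by lifting the values $f(u_i)$, with $0$ lifted to $0$. Then $f'=f-\tilde f\in E$ satisfies the same bound and kills the $u_i$. Iterating \eqref{divide} gives $a^nf'=0$ as soon as $n(k+1)>B'$. Therefore
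\begin{equation}\label{saving}
\nu(f'(M))\ge-\tfrac{k}{k+1}B'-k .
\end{equation}

\textbf{Step 4.} The kernel of $D^*(\pi)\to E$ is open and bounded. Since $M$ is compact, $\Phi^lf\to0$ for every $f$ in this kernel. Moreover $D^*(\pi)$ is the sum of $V(\pi)\otimes C_*$ and a part on which $\Phi$ is nilpotent. So the image of $\varinjlim_\Phi D^*(\pi)$ in $\cW_\pi(\psi_*)$ is $\cW_0=V(\pi)\otimes\EE(C_*)$.

Let $x\in\cW_\pi(\psi_*)$ be killed by a scalar of valuation $B>0$. For large $l_0$, the element $\Phi^{l_0}x$ comes from some $f\in E$ with $\nu(f(M))\ge-p^{l_0}B$. Apply \eqref{analytic} and \eqref{saving} with $l$ large. We find that $x$ is congruent modulo $\cW_0$ to an element killed by a scalar of valuation $\frac{k+1}{k+2}B$. By iteration, $\fm_{C_*}$ kills $\cW_\pi(\psi_*)/\cW_0$. This module is firm, so it is zero.
\end{proof}

\begin{lemma}\label{faithful}
Suppose that $\pi$ is injective as a smooth $(\ZZ/p^s)[N_0]$-module. An endomorphism $a$ of $\pi$ which kills $\cW_\pi(\psi_*)$ is zero.
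\end{lemma}

\begin{proof}
Let $P=(\ZZ/p^s)[\Gamma]=W_s(\Fp[\Gamma])$. Let $P/\mathfrak a\subseteq\EE_{\psi_*}(C_*)$ be the submodule generated by $[c]^{-1}$. For $\nu(c)$ large, $\mathfrak a$ lies in the ideal $\mathfrak b=(n(a_i)-1)_i$. Indeed, modulo $p$, a monomial with exponents in $\ZZ[1/p]_{\geq0}$ and large weight has an exponent at least $1$. In general, $[x]$ is the $p^s$-th power of any lift of $x^{1/p^s}$.

By conjugation, $\pi$ is injective over every $N_l$. By \eqref{PD}, the complex $\pi\otimes^{\rm L}_PP/\mathfrak a$ has homology only in degree $d$, and this homology embeds in $\cW_\pi(\psi_*)$. So $a$ is zero on it in the derived category of $P/\mathfrak a$. After base change to $P/\mathfrak b$, we see that $a$ kills $H_d(\Gamma_0,\pi)=\pi^{N_0}$. By conjugation it kills every $\pi^{N_l}$.
\end{proof}

\section{\'Etale modules with torsion coefficients}\label{modules}

In this section $K$ is unramified and $p$ is odd. We show that $D_\bA(\pi)$ is \'etale for all $\pi\in\cC'$, and we relate it to $\DD(\pi)$.

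Let $\bA$ be the completed localization of $(\ZZ/p^s)[[N_0]]$ at a homogeneous lift of $\Delta$. Write $\delta_x$ for $n(x)\in\bA$. The ring $\bA$ has actions $\varphi(\delta_x)=\delta_{px}$ and $a(\delta_x)=\delta_{ax}$ for $a\in\OK\x$. Up to a scalar, $\Delta$ is the symbol of $Y_0\cdots Y_{d-1}$, where $Y_j=\sum_{\lambda\in\Fq\x}\lambda^{-p^j}\delta_{[\lambda]}$. So $\FF\otimes\bA=A$.

Put $D_\bA(\pi)=\bA\widehat\otimes M$, with $a\in\OK\x$ acting by $a\otimes\gamma_a$. As in Step 1 above, this functor is exact on $\cC'$ with finitely generated values. By \eqref{psi} there is an equivariant linear map
\[
\beta:D_\bA(\pi)\to\bA\otimes_{\varphi,\bA}D_\bA(\pi),\qquad u\mapsto\sum_{x\in\OK/p}\delta_x\otimes\gamma_p^{-1}n(-x)u\quad(u\in M).
\]

For an $\FF$-representation with a central character, this is the pair $(D_A(\pi),\beta)$ of \cite{BHHMS2}. To see this, consider $\omega\circ\text{depth}$ on $I_1=U^1$ modulo its center. It is superadditive on commutators, and $p$-th powers multiply it by at least $p$. The elements of depth $2$ lie in the Frattini subgroup. So it defines the Zassenhaus filtration. By Jennings' theorem, the $\fm_{I_1}$-adic filtration is then the monomial one, and it induces a good filtration of $M$ in our sense.

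\begin{proposition}\label{etale}
For $\pi\in\cC'$, the map $\beta$ is an isomorphism.
\end{proposition}

\begin{proof}
By exactness we may take $s=1$. Write $\mathcal D=D_\bA(\pi)$. We first prove surjectivity, after extending scalars to $\Fq$. On $\varphi^*\mathcal D=\bigoplus_{x\in\Fq}\delta_{[x]}\otimes\mathcal D$, consider
\[
\nabla_n=\varphi^n(Y_0)^{-1}\sum_{\lambda\in\Fq\x}\lambda^{-1}\gamma_{1+p^n[\lambda]} .
\]
We have $\sum_\lambda\lambda^{-1}\delta_{p^n[\lambda x]}=x\varphi^n(Y_0)$. Also $\gamma_{1+p^n[\lambda]}-1$ raises the filtration of $\mathcal D$ by at least $\min(\omega(2n),p^n-1)=2p^{n-1}$. This gain becomes $2p^n$ in $\varphi^*\mathcal D$, whereas dividing by $\varphi^n(Y_0)$ loses $p^n$. So $\nabla_n$ tends pointwise to the operator $\nabla$ which multiplies $\delta_{[x]}\otimes\mathcal D$ by $x$.

The image of $\beta$ is a closed submodule stable under $\OK\x$, hence under $\nabla$. It is thus stable under the projection to $1\otimes\mathcal D$. So it contains $1\otimes\gamma_p^{-1}M=1\otimes M$, and $\beta$ is onto.

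On the noetherian domain $\bA/p$, the map $\varphi$ is the absolute Frobenius. Surjectivity shows that each Fitting ideal $\mathfrak f$ of $\mathcal D$ satisfies $\mathfrak f\subseteq\mathfrak f^p$, so it is $(0)$ or $(1)$. Hence $\beta$ is a surjection between projective modules of the same rank.
\end{proof}

Let $Z^{\rm gen}\subseteq Z$ be the affinoid of the completed perfection of $\Fpbar\widehat\otimes\bA$. It is connected, contains $\psi_*$, and lies in $Z^\circ$ by \cite[\S2.4]{BHHMS3}. An \'etale $(\varphi,\OK\x)$-module $\mathcal D$ gives the $K\x$-equivariant local system
\[
\mathcal L(\mathcal D)=\big(\mathcal D\otimes_\bA W_s(\cO_{Z^{\rm gen}})\big)^{\varphi\otimes\mathrm{Frob}=1},
\]
on which $p$ acts by $\varphi\otimes p^*$. The functor $\mathcal L$ is an equivalence. Indeed, \'etale $\varphi$-modules correspond to finite local systems on $\operatorname{Spec}\bA/p$, or equivalently on its completed perfection (cf.\ \cite[\S2.6]{BHHMS3}). The action of $p$ is precisely a descent datum from $\Fpbar$ to $\Fp$.

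For $\rho$ over a finite ring, we define $D_\bA^\otimes(\rho)$ by $\mathcal L(D_\bA^\otimes(\rho))=\rho^{(d)}|_{Z^{\rm gen}}$. Over $\FF$ this is $D_A^\otimes(\rho)$. Indeed, the perfected Lubin--Tate module of $\rho$ is $\underline\rho\otimes\cO$ on $\cB^*$, and \cite[\S2]{BHHMS3} defines $D_A^\otimes(\rho)$ by descending its $d$-th external power along the product map $(\cB^*)^d\to Z$. See \cite{Du} for this construction with $p$-adic coefficients.

\begin{proposition}\label{compare}
If $\pi\in\cC'$ and $\cW_\pi$ is lisse, then $\mathcal L(D_\bA(\pi))\cong\DD(\pi)|_{Z^{\rm gen}}$.
\end{proposition}

\begin{proof}
Let $\mathcal D'=\Hom_\bA(D_\bA(\pi),\bA)$. Evaluation gives an equivariant map $\mathcal D'\otimes_\bA\EE\to\cW_\pi$ on $Z^{\rm gen}$. It respects Frobenius, since \eqref{Phi} is dual to $\beta$. The resulting map of local systems $\mathcal L(\mathcal D')\to\LL(\pi)$ is an isomorphism at $\psi_*$ by Proposition \ref{stalk}, hence everywhere.
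\end{proof}

\section{The symmetry coming from the Igusa stack}\label{geometry}

In this section $D$ is indefinite. We compare $\cW$ with a group that depends only on a divisor of degree $d+1$, see Corollary \ref{iso}.

By \cite[Thm.~4.4.1]{DHKZ}, every Shimura datum of abelian type has an Igusa stack in the sense of \cite[Def.~5.4]{Kim}, at every prime. The torsors at the other places above $p$ are v-locally trivial, and we trivialize them. For our curves the theorem then reads as follows. There is a v-stack $\Igs$ over $\Fpbar$ with an action of $(D\otimes\mathbb A_F^{\infty,v})\x$, and an invariant map $x\mapsto\cE_x$ to rank $2$ bundles on the curve. For $t\in\cB^*(S)$, the space $\cX_t=\varprojlim_UX_U^\diamond\times_{\Spd K}S$ is
\begin{equation}\label{fibre}
\cX_t=\{(x,\alpha):\ x\in\Igs,\ \ \alpha:\cO^2\to\cE_x,\ \ \operatorname{div}(\det\alpha)=\operatorname{div}(t)\}.
\end{equation}
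This is Hecke equivariant, with $g\in\GL_2(K)$ acting by $\alpha\mapsto\alpha g$. By the Frobenius axiom of \cite{Kim}, it respects the descent of both sides to $\Div^1$.

There are two sign conventions for $X_U$. They are exchanged by $g\mapsto g/\det g$, which reverses the arrow $\alpha$. With \eqref{fibre}, the map $\det\alpha$ and Lubin--Tate theory show that a twist of $\pi$ by $\eta\circ\det$ goes with a twist of $r_v$ by $\eta^{-1}$. This is the convention of \eqref{central}.

We introduce two spaces over $\Fpbar$ that do not involve $t$:
\[
\cZ=\{(x,\ 0\to\cO\to\cE_x\xrightarrow{\lambda}\cO(1)\to0)\},\qquad
\Ig=\{(x,\ \cO(1)\oplus\cO\cong\cE_x)\}.
\]
The group $\cB$ acts on $\Ig$ through unipotent automorphisms. Let $\xi\in\cB_{d+1}(S)$. Its lifts to $H^0(\cE_x(d))$ form a $\cB_d$-torsor on $\cZ_S=\cZ\times S$. We push it out along the trace $\cB_d\to1+\cO^{\circ\circ}$, and use Teichm\"uller lifts to obtain a twist $\EE_\xi$ of $\EE$. Put
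\[
\cU(\xi)=\varinjlim_jH^1(\cZ_S,j_!j^*\EE_\xi),
\]
where $j$ runs over the quasi-compact open subspaces. Scaling $\lambda$ and $\xi$ together makes $\cU$ equivariant under $K\x$. Composing the action of $p$ with the Frobenius of $\EE$ gives an operator $\Phi$.

Let $\widetilde\Pi^j=\varinjlim_UH^j(X_{U,\overline F},\ZZ/p^s)$. For $\psi\in Z(S)$ nowhere trivial, put
\[
\cW'(t,\psi)=\varinjlim_lH^0(S,t^*\underline{\widetilde\Pi}^1\otimes\EE_\psi)^{N_{-l}},\qquad
\cI^j(t,\psi)=\varinjlim_lH^j(\Ig_S/N_{-l},\EE_\psi),
\]
where $n(x)$ acts on $\Ig_S$ as $xt\in\cB$. The prime indicates that we use $\gamma'_a=\diag(1,a^{-1})$ in place of $\gamma_a$, both for the equivariance in $\psi$ and for $\Phi$.

\begin{proposition}\label{sequence}
There is an exact sequence, functorial in $S$,
\[
0\to\cI^0(t,\psi)\to\cU(t\psi)\xrightarrow{\rho}\cW'(t,\psi)\xrightarrow{\rm res}\cI^1(t,\psi).
\]
It commutes with $\Phi$ and with the Hecke action away from $v$. The map $\rho$ is equivariant for the product map $K\x\times K\x\to K\x$. All four terms take cofiltered limits in $S$ to colimits.
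\end{proposition}

\begin{proof}
The kernel of $\alpha$ along $\operatorname{div}(t)$ defines the period map $\cX_t\to\mathbb P^1$. Over the point $\infty$ fixed by $N$, the map $\alpha$ factors through $\diag(t,1)$, so the fiber is $\Ig_S$.

On the preimage $\cX_t^\circ$ of $\mathbb A^1$, the section $\alpha(e_1)$ vanishes nowhere. There is then a unique $\lambda$ with $\lambda\alpha(e_1)=0$ and $\lambda\alpha(e_2)=t$. This identifies $\cX_t^\circ\to\cZ_S$ with the $N$-torsor of lifts of $t$. The section $\psi\cdot\alpha(e_2)$ lifts $t\psi$, so $\EE_{t\psi}$ is the descent of $\EE_\psi$. This lift is unchanged if we scale $t$. It is also unchanged if we replace $(\psi,\alpha)$ by $(a\psi,\alpha\gamma_a')$. In both cases $\lambda$ and $t\psi$ are scaled together, which gives the equivariance.

Let $O_l\subseteq\cX_t^\circ$ be the preimage of the disc of radius $p^l$. It is stable under $N_{-l}$, and its other translates are disjoint from it. The same holds for a slightly larger disc. So $O_l/N_{-l}$ is open in both $\cZ_S$ and $\cX_t/N_{-l}$, and its two closures have isomorphic neighborhoods. The extensions by zero thus have the same cohomology. These opens exhaust $\cZ_S$, and the transition maps are induced by the traces of $\cX_t/N_{-l}\to\cX_t/N_{-l-1}$. Since $\cX_t/N_{-l}$ is spatial, we obtain
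\[
\cU(t\psi)=\varinjlim_lH^1(\cX_t/N_{-l},j^\circ_!\EE_\psi),
\]
with $j^\circ$ the inclusion of $\cX_t^\circ/N_{-l}$.

By Lemma \ref{E}, we have $H^j(\cX_t,\EE)=H^0(S,t^*\underline{\widetilde\Pi}^j\otimes\EE)$ if $t$ lifts to $\Spd\Cp$. The general case follows by almost \'etale descent. The group $N$ acts trivially on $\widetilde\Pi^0$. So the groups \eqref{PD} for $H^0(\cX_t,\EE_\psi)$ are killed by all $[\psi(x)]-1$. These elements generate $W_s(R^{\circ\circ})$, so those groups vanish. By Hochschild--Serre, $\varinjlim_lH^j(\cX_t/N_{-l},\EE_\psi)$ is zero for $j=0$ and is $\cW'(t,\psi)$ for $j=1$. Excision gives the sequence.

The last assertion holds for $\cW'$ and $\cI^j$ by the continuity of cohomology of spatial diamonds \cite[\S14]{Sch17}. It follows for $\cU$.
\end{proof}

\begin{lemma}\label{Ga}
Let $t\in\cB^*(C)$ and $\psi\in Z(C)$, and let $Q$ be firm. Suppose that $\cB$ acts linearly on the sheaf $Q\otimes\OO$, and that $xt$ acts by $[\psi(x)]$ for all $x\in K$.
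\begin{enumerate}
\item If $t$ does not divide $\psi$, then $Q=0$.
\item If $\psi$ is trivial, then $\cB$ acts trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
Filtering by the $p^iQ$, we may take $s=1$. For (ii), this uses that a unipotent action of a divisible group on a $\ZZ/p^s$-module is trivial.

We reduce to $K=\Qp$. Push the sequence $0\to\cO\xrightarrow{t}\cO(1)\to C^\sharp\to0$ forward to the curve of $\Qp$, and then push it out along $\psi:K\otimes\cO\to\cO(1)$. This gives an extension $\mathcal F$ of $C^\sharp$ by $\cO(1)$, which splits exactly when $t$ divides $\psi$. Its sheaf of sections acts on $Q\otimes\OO$, the subsheaf $1+\cO^{\circ\circ}$ acting by scalars. Since $H^1(\cO)=0$, the surjection $\cO(1)\to C^\sharp$ on the curve of $\Qp$ lifts to $\mathcal F$.

Let $\epsilon^{\Qp}$ be the kernel of $1+\fm_C\to C^\sharp$. We have obtained an action of $1+\cO^{\circ\circ}$ in which $\epsilon^x$ acts by $\eta^x$, for some $\eta\in1+\fm_C$. In case (i) we have $\eta\notin\epsilon^{\Qp}$. In case (ii) we can take $\eta=1$, and both actions come from one action of $\mathbb G_a=\cB/Kt$.

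Let $u=1+X$ be the coordinate, and let $R_a$ be the ring of the perfectoid disc $|X|\le|a|$. Let $y\in Q$ be killed by $b\neq0$. Its orbit map $f\in Q[b]\otimes R_a^\circ$ satisfies $f(1)=y$ and $f(\epsilon^xu)=\eta^xf(u)$. Fix $x=p^{-m}$. Choose $n$ large, and then $|a|$ so close to $1$ that $|a|^{p^n}$ is as close to $1$ as we wish. We have
\[
a^{p^n}R_a^\circ\subseteq\widehat{\bigoplus}_{i\in\ZZ[1/p]\cap[0,p^n)}u^i\,\cO_C\langle(X/a)^{p^n}\rangle .
\]
Write $a^{p^n}f=\sum u^if_i$ accordingly. Translation by $\epsilon^x$ fixes $(X/a)^{p^n}$ modulo $b$. Hence $(\epsilon^{ix}-\eta^x)f_i=0$ for all $i$.

In case (i), the distance $\delta$ from $\eta$ to the closed set $\epsilon^{\Qp}$ is positive, and $|\epsilon^{ix}-\eta^x|\ge\delta^{1/p^m}$. Letting $m$ grow gives $\fm_Cy=0$. So $Q=0$.

In case (ii), fix $c\in\fm_C$. Then $cf_i=0$ unless $i\in p^{m-m_0}\ZZ$, where $m_0$ depends only on $c$. On any fixed disc, these $u^i$ are $1$ modulo $b$ and $(X/a)^{p^n}$ is $0$ modulo $b$, once $m$ and $n$ are large. So that disc fixes $ca^{p^n}y$. It therefore fixes $\fm_CQ=Q$.
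\end{proof}

\begin{corollary}\label{iso}
If $S$ is strictly totally disconnected and the divisors of $t$ and $\psi$ are disjoint, then $\rho:\cU(t\psi)\to\cW'(t,\psi)$ is an isomorphism.
\end{corollary}

\begin{proof}
We show that $\cI^j(t,\psi)=0$. By continuity we may assume $S=\Spa(C,C^+)$, and by Lemma \ref{E}(iii) we may take $C^+=\cO_C$. Put $Q=\cI^j(t,\psi)$. The same lemma shows that $\cI^j$ takes the value $Q\otimes\OO(S')$ on any $S'$ over $C$. The group $\cB(S')$ acts on it through $\Ig$, and $xt$ acts by $[\psi(x)]^{-1}$. Lemma \ref{Ga}(i) applies.
\end{proof}

When the divisors meet, we use the following instead.

\begin{lemma}\label{constant}
Let $S$ be the perfection of a closed disc over $C$ with finitely many disjoint open discs removed. Let $t\in\cB^*(S)$, $0\neq\chi\in\cB_{d-1}(C)$ and $\sigma\in\cI^1(t,t\chi)^{\Phi=1}$. If $y,y'\in S(C)$ satisfy $t(y)=t(y')$, then $\sigma(y)=\sigma(y')$.
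\end{lemma}

\begin{proof}
Multiplication by $\chi$ followed by the trace is a character of $\cB$. Let $\mathcal K(S)$ be $R\Gamma(\Ig_S,\EE)$, with its $\cB(S)$-action twisted by this character. By \eqref{PD} we have $\cI^1(t,t\chi)=H_{d-1}(\Gamma t,\mathcal K(S))$.

Put $t'=t(y)$ and $Q_i=H_i(\Gamma t',\mathcal K(C))$. By Lemma \ref{Ga}(ii), the group $\cB(S)$ acts trivially on $H_i(\Gamma t',\mathcal K(S))=Q_i\otimes\OO(S)$. The group $\Gamma$ has no higher homology on trivial $p$-power torsion modules. Letting $\Gamma^2$ act through $(t,t')$, we obtain functorial maps that commute with $\Phi$:
\[
\cI^1(t,t\chi)\to H_{d-1}(\Gamma^2,\mathcal K(S))\xleftarrow{\ \sim\ }Q_{d-1}\otimes\OO(S).
\]
At $y$ and $y'$ the first map is the same isomorphism. It remains to see that a $\Phi$-invariant element of $Q_{d-1}\otimes\OO(S)$ is constant.

By the Mittag-Leffler decomposition \cite[\S2.2]{FvdP}, the ring $\OO(S)$ has a topological basis consisting of $1$ and the $[z_j^i]$ with $i\in\ZZ[1/p]_{>0}$. There is one function $z_j$ for the outer boundary and one for each hole. Frobenius multiplies $i$ by $p$. An element of $Q_{d-1}\otimes\OO(S)$ has finitely many nonzero coefficients, and $\Phi$ is bijective on $Q_{d-1}$. So an invariant element has only a constant term.
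\end{proof}

\section{The main theorem on \texorpdfstring{$\DD(\pi)$}{D(pi)}}\label{main}

In this section we return to the notation of \S\ref{intro} and prove Theorems \ref{thmA} and \ref{thmB}. Let $Z'$ be a compact open subgroup of the center $K\x$, and put $\widetilde M=(\pi^{Z'})^\vee$. We use two standard facts.
\begin{enumerate}
\item[(a)] For $m$ large, $\widetilde M$ is finite free over $\Lambda=\Zp[[H]]$. Indeed, $H$ is torsion-free and acts freely on the tower, whose localized cohomology lies in a single degree.
\item[(b)] Let $\sigma$ be a locally algebraic representation of an open subgroup $H'\subseteq H$. Then $\sigma\otimes_{\Zp[[H']]}\widetilde M$ is dual to a space of classical forms, and $\TT$ acts semisimply on it. Its eigensystems $\lambda$ satisfy local-global compatibility at $v$ \cite{Sai09,Ski09}. In particular, a factor $\operatorname{Sym}^k\otimes\det^{-k/2}$ at an embedding of $K$ gives two Hodge--Tate weights of $r_{\lambda,v}$ that differ by $k+1$.
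\end{enumerate}

The following is proved in the appendix.

\begin{proposition}\label{finite}
For every open ideal $I\subseteq\TT$ we have $\pi[I]\in\cC'$.
\end{proposition}

Until further notice $D$ is indefinite. We write $\cW'$ and $\LL'$ for the variants of $\cW$ and $\LL$ defined with $\gamma'_a$. They are obtained by letting $g$ act through $g/\det g$, so \S\ref{local} applies to them.

Fix $I$, and a finite Galois extension $L/K$ which trivializes $r_v$ modulo $I$. Put $Y=\Spd\widehat{LK^{\rm ab}}$. It is finite \'etale over $\cB^*$, and it is a torsor over $\Div^1$ under a quotient of the Weil group $W_K$. Let $Y_n\subseteq Y^n$ be the locus where the $n$ divisors are disjoint. We write $t_i\in\cB^*$ for the image of the $i$-th coordinate.

By the field of norms, $Y_C=Y\times\Spa C$ is a perfected punctured open disc. The fiber of $Y_C$ over a point of $\Div^1(C)$ is a closed set of classical points, which meets each closed annulus in a compact set. Removing classical points does not disconnect a Berkovich disc. By induction on $n$, the locus in $Y_n\times S$ that avoids finitely many given divisors is a v-cover of $S$ with connected geometric fibers.

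Number the coordinates of $Y_{d+1}$ from $0$ to $d$. Let $\cU_I$ be the $U^v$-invariant, $I$-torsion part of $\cU(t_0\cdots t_d)$. For each $i$, Corollary \ref{iso} gives an isomorphism of v-sheaves on $Y_{d+1}$,
\begin{equation}\label{rho}
\rho_i:\cU_I\xrightarrow{\ \sim\ }\cW'_{\Pi[I]}\Big(\prod_{j\ne i}t_j\Big).
\end{equation}

\begin{proposition}\label{lisse}
The sheaf $\cW'_{\Pi[I]}$ is lisse, and $\LL'(\Pi[I])$ is constant on $Y_d$.
\end{proposition}

\begin{proof}
Exchanging one coordinate at a time by \eqref{rho}, we see that the two pullbacks of $\cW'_{\Pi[I]}$ from $Y_d$ to $Y_{2d}$ are isomorphic. Over $\psi_*$ this sheaf has the form $V\otimes\EE$, by Propositions \ref{finite} and \ref{stalk} and flatness. Any $S\to Y_d$ has a v-cover that lives over $C_*$ and carries a point of $Y_d$ disjoint from both the given point and $\psi_*$. Comparing each of these two with the new point proves that the sheaf is lisse.

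For $z\in Y_d(C)$, the local system is constant on the open subset of $Y_d\times\Spa C$ that avoids $z$. These opens form a cover, and their finite intersections are nonempty and connected. So the local system is constant on $Y_d\times\Spa C$. Base change from $\Fpbar$ to $C$ does not change open and closed subsets \cite[Thm.~19.5]{Sch17}. Hence it is constant on $Y_d$.
\end{proof}

Put
\[
V_I=H^0(Y_{d+1},\cU_I)^{\Phi=1}\overset{\rho_0}{=}H^0(Y_d,\LL'(\Pi[I])),\qquad V=\varinjlim_IV_I .
\]
By connectedness, $V_I$ does not depend on $L$, and $V\cong\cW'_\Pi(\psi_*)^{\Phi=1}$. The first description gives a $\TT$-linear action of $W_K^{d+1}\rtimes\mathfrak S_{d+1}$ on $V$. The second, together with $\Pi=r\otimes\pi$, gives an action $a\mapsto a_0$ of $\operatorname{End}_\TT(r)$. This action commutes with $W_K^d\rtimes\mathfrak S_d$, and the $0$-th copy of $W_K$ acts by $g\mapsto r(g)_0$. Conjugating by permutations gives actions $a\mapsto a_i$ for $0\le i\le d$.

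\begin{lemma}\label{diagonal}
Let $x\in V$ and $g\in\Gal(\overline K/K^{\rm ab})$. The transposition $(0\,1)$ fixes $x'=(g,g,1,\dots,1)x-x$.
\end{lemma}

\begin{proof}
Take $I$ with $x\in V_I$. Fix $(y_2,\dots,y_d)\in Y_{d-1}(C)$ and put $\chi=t_2\cdots t_d$. Let $Y'\subseteq Y_C$ be the locus avoiding these divisors. The second description of $V_I$ gives a section $x(y_0;y_1)\in\cW'(t_0,t_1\chi)$ for all $y_0,y_1\in Y'$, including the case $y_0=y_1$.

Let $y\in Y'(C)$ have image $t\in\cB^*(C)$. The points $y$ and $gy$ lie in an affinoid of $Y'$ as in Lemma \ref{constant}. Applying that lemma to the restriction of $x$ to the diagonal gives $\operatorname{res}x'(y;y)=0$. So $x'(y;y)=\rho(u)$ for some $u\in\cU(t^2\chi)$.

Now keep $y_0=y$ and let $y_1$ vary in a small disc around $y$. At the center we have $\rho_0=\rho_1$. By the continuity in Proposition \ref{sequence}, $u$ extends to a disc on which $\rho_0(u)=x'(y_0;y_1)$ and $\rho_1(u)=x'(y_1;y_0)$. This disc contains a $C$-point $y_1$ whose divisor differs from that of $y_0$. There $\rho_0$ and $\rho_1$ are bijective, so $x'$ and $(0\,1)x'$ agree at one point of $Y_{d+1}$. They are therefore equal.
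\end{proof}

\begin{lemma}\label{density}
Let $J\subseteq\TT$ be an ideal such that $\lambda(J)\ne0$ for every classical $\lambda$ with $r_{\lambda,v}$ absolutely irreducible. Then $V=JV$.
\end{lemma}

\begin{proof}
Take $j$ large and odd, and let $H'$ be the image of $U^j$. Let $\eta$ be the character of $U^j/U^{j+1}$ attached to a ramified simple stratum. Every irreducible smooth representation containing $\eta^{\pm1}$ is supercuspidal \cite[\S14]{BH06}. By (b), the submodule $\widetilde M[J]$ maps to zero in $(\eta\otimes\sigma)\otimes_{\Zp[[H']]}\widetilde M$ for all algebraic $\sigma$. Polynomials are dense among the continuous functions on $H'$, so (a) gives $\widetilde M[J]=0$.

Dualizing and shrinking $Z'$, we get $\Pi=J\Pi=\bigcup_IJ\,\Pi[I]$. The lemma follows from the exactness in Proposition \ref{stalk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
\textbf{Step 1: $D$ indefinite.} Let $J_1$ be the annihilator of $\operatorname{End}_\TT(r)/\TT[r(W_K)]$. It kills the commutators $[a_0,b_1]$, since $a_0$ commutes with the copy of $W_K$ of index $1$. By Burnside's theorem, Lemma \ref{density} applies to $J_1$. So the $d+1$ actions of $\operatorname{End}_\TT(r)$ commute. Morita equivalence gives
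\[
V=r^{\otimes(d+1)}\otimes_\TT M_0 .
\]
Here $W_K^{d+1}$ acts through $r$. The group $\mathfrak S_{d+1}$ acts by permutations tensored with some action on $M_0$.

Let $\iota$ be the action of $(0\,1)$ on $M_0$. Let $J_2$ be generated by the coordinates of the symmetric tensors $gx\otimes gx-x\otimes x$, for $x\in r$ and $g\in\Gal(\overline K/K^{\rm ab})$. Lemma \ref{diagonal} gives $J_2(\iota-1)=0$. If $\lambda(J_2)=0$, then all commutators act on $r_{\lambda,v}$ by $\pm1$. If $r_{\lambda,v}$ is also absolutely irreducible, its projective image is finite, which contradicts (b). So Lemma \ref{density} applies to $J_2$, and $\iota=1$. Hence $\mathfrak S_{d+1}$ acts trivially on $M_0$.

Remove the $0$-th factor and descend along $Y_d\to\Div^{d,\circ}$. By Proposition \ref{lisse} we get $\LL'(\pi[I])=r_v^{(d)}\otimes_\TT M_0[I]$. On $\pi$ we have $\gamma_a=\zeta(a)\gamma'_a$. Thus $\LL$ is the tensor product of $\LL'$ with the constant sheaf $(\TT/I\otimes W(\Fpbar))^{\zeta(p)\mathrm{Frob}=1}$, which has rank one and on which $K\x$ acts by $\zeta$. By Lubin--Tate theory this sheaf is $\zeta^{(d)}$. Since $r_v\otimes\zeta=r_v(1)^\vee$, we obtain
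\begin{equation}\label{typic}
\cW_\pi=\big((r_v(1)^\vee)^{(d)}\otimes_\TT M_0\big)\otimes\EE\qquad\text{on }Z^\circ .
\end{equation}
The Hecke operators away from $v$ act through $M_0$. The module $\cM=M_0^\vee$ is finitely generated because $M_0[\fm]$ is finite. Dualizing gives the required isomorphism.

\textbf{Step 2: $D$ definite.} Fix $I$. By Chebotarev's theorem, there is a good place $w$ whose norm $q_w$ and Frobenius $r(\mathrm{Fr}_w)$ are both $1$ modulo $I$. The Hecke operators at $w$ then satisfy $S_w\equiv1$ and $T_w\equiv q_w+1$ modulo $I$. Those away from $w$ still generate $\TT$ topologically. Let $D'$ be obtained from $D$ by changing the invariants at $w$ and at one infinite place. Let $\Pi$ be attached to $D'$, with maximal level at $w$.

We use the \v Cerednik--Drinfeld uniformization \cite{BZ}. For small $U_v$, the curves have totally degenerate regular semistable models at $w$. Their dual graphs are
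\[
D\x\backslash\big(\mathcal T\times\ZZ\times(D\otimes\mathbb A_F^{\infty,w})\x/U^{v,w}U_v\big),
\]
where $\mathcal T$ is the tree at $w$. A uniformizer $\phi$ of $D'_w$ translates $\ZZ$, and $\mathrm{Fr}_w$ acts as a power $\phi'$ of $\phi$. Let $\partial:C^0\to C^1$ be the limit over $U_v$ of the cochain complexes with values in $\Qp/\Zp$, localized at $\fm$. Let $\partial^*$ be the adjoint map. Since $\fm$ is non-Eisenstein, $\partial$ is injective. There is an exact sequence
\[
0\to\Pi_0\to\Pi\to(\ker\partial^*)(-1)\to0,\qquad\Pi_0=C^1/\partial C^0 .
\]
By the Picard--Lefschetz formula, the monodromy operator $\cN$ at $w$ is induced by the natural map $\ker\partial^*\to\Pi_0$. Hence $\ker\cN/\Pi_0\cong\ker\partial^*\partial$. The $\phi$-invariants in $C^0$ are $\pi[S_w-1]$, and $\partial^*\partial$ acts on them by $q_w+1-T_w$. Therefore
\begin{equation}\label{raise}
\pi[I]\cong(\ker\cN/\Pi_0)^{\phi=1}[I].
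\end{equation}

The modules $C^0$ and $C^1$ are injective over $N_0$, which acts freely on vertices and edges. So $\Pi_0$ is injective over $N_0$ as well. It follows that $\cW_{\ker\cN/\Pi_0}=\cW_{\ker\cN}/\cW_{\Pi_0}$, and that $\cW_{\Pi_0}$ is divisible. The operator $\theta=\phi'^{-1}\mathrm{Fr}_w-q_w$ maps $\Pi$ to $\Pi_0$ and acts on $\Pi_0$ by $1-q_w$. Hence $\cW_{\Pi_0}=\theta\,\cW_\Pi$.

By Step 1, the sheaf $\cW_\Pi$ has the form \eqref{typic} with multiplicity module $r\otimes M_0$. The operators $\cN$, $\theta$ and $\phi$ act through this module. So \eqref{raise} shows that $\cW_{\pi[I]}$ is lisse, and that $\DD(\pi[I])\cong r_v(1)^{(d)}\otimes\cM_I$ for a finite $\TT/I$-module $\cM_I$.

The possible isomorphism classes of $\cM_I$ form a finite nonempty set. By left exactness, these sets form an inverse system under reduction. Choose a compatible family for $I=\fm^n$ and put $\cM=\varprojlim\cM_I$.

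\textbf{Step 3.} In both cases, an element of $\TT$ that kills $\cM$ kills $\cW_\pi(\psi_*)$. By (a) and Lemma \ref{faithful}, it kills every $\pi^{Z'}[p^s]$. So it is zero, and $\cM$ is faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The first assertion follows from Propositions \ref{finite} and \ref{etale}. For the isomorphism, restrict Theorem \ref{thmA} to $Z^{\rm gen}$, then use Proposition \ref{compare} and the equivalence $\mathcal L$.
\end{proof}

\begin{remark}\label{factor}
The local factor considered in \cite{BHHMS3,Wang1,Wang2} is cut out by Hecke operators away from $v$ in a sum of copies of $\overline\pi$, at a smaller level. These operators act on the multiplicity module. So $D_A$ of the local factor is again a sum of copies of $D_A^\otimes(\rbar_v(1))$. Under the hypotheses of those papers its rank is known to be $2^d$, so there is exactly one copy.
\end{remark}

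\appendix
\section{Proof of Proposition \ref{finite}}

In this appendix we compare the growth of the Casimir operator with the growth of the Sen weights.

\begin{lemma}\label{Sen}
There is a constant $c$ with the following property. If $l\geq0$ and $\lambda:\TT\to\overline{\ZZ}_p$ satisfies $v_p(\lambda(\fm))\ge p^{-l}$, then the Sen weights of $r_{\lambda,v}$ have valuation at least $-l-c$.
\end{lemma}

\begin{proof}
On $\widetilde\bA^{(0,p^{-l}]}$ we use $\val_l(\sum p^k[x_k])=\inf(v(x_k)+kp^l)$, where $v(p^\flat)=1$. For $l=0$ this ring satisfies the Tate--Sen conditions \cite[Prop.~4.2.1]{BC08}, say with constants $c_1=c_2=1$ and $c_3=2$. Choose $L/K$ finite Galois such that $r(G_L)\equiv1$ modulo $\fm^8$. Let $H_L$ be the kernel of $\varepsilon$ on $G_L$, and let $R_n$ be a normalized trace on the $H_L$-invariants, with $n$ large.

The image of $R_n$ is a ring of Laurent series in one variable with a Gauss valuation \cite[\S7]{Col08}. So we can fix $\gamma\neq1$ in $G_L/H_L$, close to $1$, such that $(\gamma-1)R_n$ raises $\val_0$ by at least $1$.

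Suppose that a $\Zp$-linear operator $T$ on the $H_L$-invariants satisfies $\val_0(Tx)\ge\val_0(x)-c'$. Applying this to each Teichm\"uller term gives the same bound for $\val_l$. So the Tate--Sen conditions and the bound on $(\gamma-1)R_n$ hold for all $l$, with the same constants and the same $n$. They persist after tensoring with a ring of integers containing $\lambda(\TT)$, valued by $p^lv_p$.

On $G_L$ we have $\val_l(r_\lambda-1)\ge8>c_1+2c_2+2c_3$. By \cite[Prop.~3.2.6]{BC08}, there is an $H_L$-invariant basis in which $G_L$ acts by matrices over the image of $R_n$, congruent to $1$ up to valuation at least $1$. The coordinates of $(\gamma-1)^k$ applied to this basis then satisfy $\val_l\ge k$.

Apply Fontaine's map $\theta\circ\varphi^{-l}$, which satisfies $v_p\circ\theta\circ\varphi^{-l}\ge p^{-l}\val_l$. We get a basis of the Sen module. In it, the Sen operator $\log\gamma/\log\varepsilon(\gamma)$ has entries of valuation at least
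\[
\min_{k\geq1}\big(kp^{-l}-v_p(k)\big)-v_p(\log\varepsilon(\gamma))\ge-l-c.\qedhere
\]
\end{proof}

Fix $H$, and fix $\tau_0$ larger than twice each weight. Let $\Lambda_\tau$ be the completion of $\Lambda[1/p]$ for $\nu_\tau$, and let $\overline\Lambda=\Lambda/p$. For $\tau>\tau_0$ we have
\begin{equation}\label{gain}
\nu_\tau(\lambda)\ge\nu_{\tau_0}(\lambda)+\tau-\tau_0\qquad(\lambda\in p\Lambda).
\end{equation}
Given $\theta$, put $\theta_k=\theta-k\tau$. Every $\lambda\in F^\theta\Lambda_\tau$ is uniquely a sum $\sum_{k\in\ZZ}p^k\lambda_k$, where $\lambda_k\in\Lambda$ involves only monomials of weight in $[\theta_k,\theta_k+\tau)$. By \eqref{gain}, the \emph{digit maps}
\begin{equation}\label{digit}
F^\theta\Lambda_\tau\to F^{\theta_k}\overline\Lambda/F^{\theta_k+\tau-\tau_0}\overline\Lambda,\qquad\lambda\mapsto\bar\lambda_k,
\end{equation}
are right $\Lambda$-linear.

\begin{lemma}\label{division}
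Let $J\subseteq\Lambda^\rho$ be a left submodule and $J'=\{u:pu\in J\}$. There is a constant $c$ such that, for all $\theta$ and all large $\tau$,
\[
(F^\theta\Lambda_\tau\cdot J)\cap F^{\theta+\tau}\Lambda_\tau^\rho\subseteq F^{\theta+\tau-c}\Lambda_\tau\cdot J' .
\]
\end{lemma}

\begin{proof}
Let $\mathbf j$ be a column of generators of $J$. Fix rows $z_a$ over $\Lambda$ whose reductions generate the relations of $\mathbf j$ modulo $p\Lambda^\rho$. Then $z_a\mathbf j\in pJ'$.

Let $\lambda\mathbf j$ lie in the left side, with $\lambda$ a row over $F^\theta\Lambda_\tau$. By \eqref{digit}, we have $\bar\lambda_k\bar{\mathbf j}\in F^{\theta_k+\tau-\tau_0}$. By Artin--Rees over $\overline\Lambda$, we can write $\bar\lambda_k=\sum\bar\mu_a\bar z_a+\bar\eta$ with $\bar\mu_a\in F^{\theta_k-O(1)}$ and $\bar\eta\in F^{\theta_k+\tau-O(1)}$. Lift these monomial by monomial. By \eqref{gain}, we get $\lambda_k-\sum\mu_az_a\in F^{\theta_k+\tau-O(1)}$ for $\nu_\tau$. So $p^k\lambda_k\mathbf j$ lies in the right side. Finally, the sum of all but finitely many $p^k\lambda_k$ lies in $F^{\theta+\tau}$.
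\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
By d\'evissage it suffices to treat $\pi[\fm]$. Its dual is $\widetilde M/\fm$ for $Z'$ small. Write $\widetilde M=\Lambda^\rho$. We take $\tau=2e\kappa$ with $\kappa$ a large integer, and extend $\nu_\tau$ to $K\otimes\Lambda_\tau$ by $\nu_\tau(\varpi)=2\kappa$. Put
\[
\mathsf e=\sum a_i^*\otimes\log n(a_i),\quad
\mathsf h=\sum\frac{a_i^*}{p^m}\otimes\log\gamma_{\exp(p^ma_i)},\quad
\mathsf f=\sum\frac{a_i^*}{p^m\varpi}\otimes\log\bar n(p^m\varpi a_i),
\]
and $\Omega=(2\mathsf h-1)^2+4\mathsf{ef}$. At each embedding of $K$, the element $\Omega$ acts on $\operatorname{Sym}^k\otimes\det^{-k/2}$ by $(k+1)^2$.

\textbf{Step 1: an equation for $\Omega$.} The discriminant of the Sen polynomial is a function on the rigid generic fiber of $\TT$, with coefficients in $K$ \cite{BC08}. Each component of $\operatorname{Spec}\TT$ of characteristic $0$ is finite over a power series ring over $\Zp$, whose variables we lift to $\fm$. Take the characteristic polynomial of the discriminant over the corresponding open polydisc. Multiply these polynomials over all components, and call $x$ the union of the variables. We get
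\[
P(X)=X^n+\sum_{i=1}^n\sum_\mu c_{i,\mu}x^\mu X^{n-i},\qquad c_{i,\mu}\in K .
\]
Lemma \ref{Sen} and the Cauchy inequalities give
\begin{equation}\label{Cauchy}
v_p(c_{i,\mu})+|\mu|p^{-l}\ge-2il-O(1)\qquad\text{for all }l\ge0 .
\end{equation}
The $x$'s act on $\widetilde M$ by commuting matrices that are nilpotent modulo the maximal ideal of $\Lambda$. So $\nu_\tau(x^\mu u)\ge|\mu|/\rho-1$ for $u\in\widetilde M$. Thus $P(\Omega)$ is a bounded operator on $K\otimes\Lambda_\tau^\rho$.

For $\tau$ large, every algebraic representation $\sigma$ of $H$ extends to $\Lambda_\tau$, because each $b^p$ is divisible by $p$ on the standard lattice. By (b), $P(\Omega)$ vanishes on every $\sigma\otimes_\Lambda\widetilde M$. Polynomials in the matrix entries are dense among the locally analytic functions on $H$ of a fixed radius, by Amice's theorem. So an element of $\Lambda_\tau$ that kills every $\sigma$ has all its Mahler coefficients equal to zero. Hence $P(\Omega)=0$ on $K\otimes\Lambda_\tau^\rho$ (compare \cite{DPS}).

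\textbf{Step 2: the symbols of $\Omega$.} In a logarithm, only the terms $b^{p^a}/p^a$ can dominate. Such a term has depth $j$ if $(1+b)^{p^a}$ does. Its contribution to $\mathsf e$, $\mathsf h$ or $\mathsf f$ has valuation
\[
\omega(j)-\kappa j+2\kappa c_0+\kappa,\qquad\omega(j)-\kappa j+2\kappa c_0,\qquad\omega(j)-\kappa j+2\kappa c_0-\kappa
\]
respectively. Here $j$ is odd for $\mathsf e$ and $\mathsf f$, and even for $\mathsf h$. Up to a unit, the sum of the terms of depth $j$ in $\mathsf e$ has symbol $\mathsf Y_j=\sum\bar a_i^*y_i^{p^a}$, over the $a_i$ of one valuation. Define $\mathsf H_j$ and $\mathsf Z_j$ in the same way.

For $j$ large and odd, choose $\omega(j)-\omega(j-1)<\kappa<\omega(j+1)-\omega(j)$. Then $j$ is the only minimum of $\omega(j)-\kappa j$, and the symbol of $\Omega$ is a unit times $\mathsf Y_j\mathsf Z_j$. For $j$ large and even, choose $\kappa=\omega(j+1)-\omega(j)$. Then $j$ is a minimum, and the only even one. The symbol of $\Omega$ is a unit times $\mathsf H_j^2$ modulo the $z_i$. In both cases $\tau\asymp p^{j/2e}$, so
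\begin{equation}\label{size}
\nu_\tau(\Omega)=-2\tau\log_p\tau+O(\tau).
\end{equation}

\textbf{Step 3: these symbols act nilpotently on $\gr(\widetilde M/\fm)$.} Write $\Omega^n=\sum a_i\otimes\Omega_i$. Let $\Omega'$ be one of the $\Omega_i$ that contribute to the symbol, and put $\theta=\nu_\tau(\Omega')$. Let $u$ be a basis vector of $\widetilde M$. For an integer $k$ to be chosen, put $J=(x)^k\widetilde M$.

Expand $P(\Omega)u=0$, and use \eqref{size} and \eqref{Cauchy} with $2\rho\tau\le p^l<2p\rho\tau$. The finitely many terms with $|\mu|<k$ have valuation at least $-2(n-1)\tau\log_p\tau-O_k(\tau)$. They are negligible for large $\tau$. In each other term we factor out a monomial of degree $k$ in $x$. This gives
\[
\Omega'u\equiv u'\pmod{F^{\theta+1}},\qquad u'\in F^{\theta-a\tau}\Lambda_\tau\cdot J,
\]
for $\tau$ large in terms of $k$. The integer $a\geq0$ is \emph{independent of $k$ and $\tau$}.

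By Artin--Rees for the central ideal $(x)$ of $\Lambda[x]$, we can now choose $k$ with $J\cap p^a\widetilde M\subseteq p^a\fm\widetilde M$. Applying Lemma \ref{division} $a$ times gives $u'\in F^{\theta-c}\Lambda_\tau\cdot\fm\widetilde M$, with $c$ independent of $\tau$. Take $\tau>c+\tau_0$ and apply the digit maps \eqref{digit} for $\theta-c$. They show that each coefficient of the symbol of $\Omega'$, viewed as a Laurent polynomial in $\bar p$, kills the image of $u$ in $\gr(\widetilde M/\fm)$. These images generate, so the symbol of $\Omega^n$ kills $\gr K\otimes_{\Fp}\gr(\widetilde M/\fm)$.

\textbf{Step 4.} Consider the part of the support of $\gr(\widetilde M/\fm)$ where $\Delta\ne0$. Each $\mathsf Y_j$ is invertible there, so $\mathsf Z_j$ vanishes for all large odd $j$. The support is defined over $\Fp$, so the Galois conjugates of $\mathsf Z_j$ vanish too. Since the $\bar a_i^*$ of one valuation form a basis of $\Fq$, all the $z_i$ vanish. Then $\mathsf H_j$ vanishes for all large even $j$, and in the same way all the $h_i$ vanish. This is the condition defining $\cC'$.
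\end{proof}

\end{document}
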